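\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\bwp}{\texttt{BANDWIDTH}}
\newcommand{\ldp}{\texttt{LINE DISTORTION}}
\newcommand{\tp}{\texttt{3-PARTITION}}
\newcommand{\bw}{\operatorname{bw}}

\begin{document}

\title{Bandwidth is Hard to Approximate within Almost Logarithmic Factors\\
Even on Grids and Caterpillars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \bwp{} problem asks for an ordering of the vertices of a graph in which the
longest edge is as short as possible. On caterpillars it can be approximated
within $O(\log n/\log\log n)$, whereas the strongest known hardness factor, even
for general graphs, is of order $\sqrt{\log n/\log\log n}$. We close this gap for
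caterpillars. Unless NP has quasi-polynomial time algorithms, no polynomial time
algorithm achieves the ratio $(\log n)^{1-\varepsilon}$ for any $\varepsilon>0$.
Unless NP can be decided in time $2^{n^\delta}$ for every $\delta>0$, the best
ratio on caterpillars is $\Theta(\log n/\log\log n)$. Both lower bounds hold for
caterpillars of maximum degree three that are solid grid graphs. They follow from
a general reduction from \tp{} that needs no PCP theorem. The reduction gives the
same lower bounds for embedding an unweighted tree into the line with minimum
distortion, and shows that this problem has no constant factor approximation
unless P=NP.
\end{abstract}

\section{Model and Setting}

In the \bwp{} problem the $n$ vertices of a graph $G$ are to be numbered from $1$
to $n$ so that the largest difference between the numbers of two adjacent
vertices is minimised. The optimum is the \emph{bandwidth} $\bw(G)$. The problem
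originates in the solution of sparse linear systems, such as those of finite
element models, where a good numbering confines all non-zero entries to a narrow
band around the diagonal~\cite{CM69}. We study it on two very restricted classes
of graphs. A \emph{caterpillar} is a tree with a path, its \emph{spine}, that
contains every vertex of degree at least three. The paths that hang off the spine
are its \emph{hairs}, and they may have any length. A \emph{solid grid graph} is
a finite connected subgraph of the square grid in which every bounded face is a
unit square.

Polylogarithmic approximation ratios are known for all graphs~\cite{Feige00,DV01},
and Feige and Talwar~\cite{FT09} obtained the ratio $O(\log n/\log\log n)$ for
caterpillars. On the negative side, Unger~\cite{Unger98} and Dubey, Feige and
Unger~\cite{DFU11} showed that every constant ratio is NP-hard to achieve on
caterpillars. The latter paper also shows that, for a small constant $c$, the
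ratio $c\sqrt{\log n/\log\log n}$ would give quasi-polynomial time algorithms for
NP. We know of no stronger bound for any class of graphs. Is the right ratio for
caterpillars close to $\sqrt{\log n}$, or close to $\log n$?

We prove that it is close to $\log n$. Write QP for
$\mathrm{DTIME}(2^{(\log n)^{O(1)}})$ and SUBEXP for
$\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$. Under the assumption
$\mathrm{NP}\not\subseteq\mathrm{QP}$ of~\cite{DFU11} we exclude the ratio
$(\log n)^{1-\varepsilon}$ for every $\varepsilon>0$. Under the assumption
$\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$ we show that the algorithm of Feige and
Talwar is optimal up to a constant factor. Neither assumption requires the
Exponential Time Hypothesis to be true.

A related problem is \ldp. Here the shortest path metric of a connected
unweighted graph is to be embedded into the real line so that no distance shrinks
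and the largest stretch of an edge, the \emph{distortion}, is minimised. B\u{a}doiu
\emph{et al.}~\cite{BDG05} gave an $O(\sqrt n)$ approximation, improved it to
$\widetilde O(n^{1/3})$ for trees, and proved NP-hardness for some constant ratio
greater than one. Polynomial hardness is known if edges may have
weights~\cite{BCIS05}. For unweighted graphs it has, to our knowledge, remained
open whether a constant ratio is achievable. We show that it is not, even for
trees, unless P=NP, and that our two lower bounds for \bwp{} carry over.

Our starting point is Feldmann's reduction for balanced
partitioning~\cite{Feldmann13}. He turns each integer of a \tp{} instance into a
gadget, and pads the gadgets in proportion to the approximation ratio until no
approximate solution can afford to break one. Such a solution then has to solve
the packing problem exactly. Two obstacles arise when this is tried for \bwp.
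First, an approximate solution may compress or fold a gadget, so the number of its
vertices says little about the room it takes. We therefore represent an integer
by the number of \emph{coloured rods} in a chain. The rods are padded so that
different colours exclude each other however they are compressed, and the sequence
of colours prevents folding. Second, violating such a constraint has only an
additive cost. We therefore build the rods from smaller copies of the whole
construction, so that the costs add up over $k$ levels. Each level increases the
size only by a factor polynomial in $k$ and the size of the instance. This is what
makes the final bound tight.

\paragraph*{Related Work.}
Papadimitriou~\cite{Papadimitriou76} proved that \bwp{} is NP-hard. Garey
\emph{et al.}~\cite{GGJK78} used \tp{} to extend this to trees of maximum degree
three, and Monien~\cite{Monien86} extended it to caterpillars with hairs of length
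at most three. For general graphs the ratio $O(\log^3 n\sqrt{\log\log n})$ is due
to Dunagan and Vempala~\cite{DV01}, and for trees Gupta~\cite{Gupta01} achieves
$O(\log^{2.5}n)$. Both algorithms are randomised.

Two of our ingredients come from earlier work on bandwidth. Replacing orderings by
assignments to buckets is standard; see~\cite{FT09,DFU11}. The idea of forcing a
long path to pass over a recursively built subgraph, and so gaining a fixed amount
per level, appears in the trees of low density and large bandwidth of Chung and
Seymour~\cite{CS89}. The reductions of~\cite{Unger98,DFU11} are recursive as well.
What we add is a single level of polynomial size that encodes \tp{} exactly in
spite of compression.

\section{A General Reduction}

We reduce from the following problem, which is NP-complete even if its integers
are written in unary~\cite{GJ79}.

\begin{dfn}[\tp]
Given positive integers $a_1,\ldots,a_N$ and $s$, where $N=3m$,
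$s/4<a_i<s/2$ for all $i$, and $\sum_i a_i=ms$, decide whether the $a_i$ can be
split into $m$ triples of sum $s$. We call $\sigma=ms$ the \emph{size} of the
instance.
\end{dfn}

We need the integers to be distinct multiples of three. So let
\[
b_i=3\bigl((3N+1)a_i+i\bigr)\qquad\text{and}\qquad b=3\bigl((3N+1)s+3N\bigr).
\]
A \emph{packing} consists of integers $x_1,\ldots,x_N$ such that the intervals
$[x_i,x_i+b_i]$ lie in $[0,mb]$, have disjoint interiors, and have no multiple of
$b$ in their interiors. For a triple of sum $s$ the three values $b_i$ add up to
at most $b$. Hence a solvable instance has a packing in which every $x_i$ is a
multiple of three. Conversely, a packing splits the $b_i$ into $m$ groups of sum at
most $b$. The $a_i$ of each group then add up to at most $s$, hence to exactly
$s$, and the bounds on the $a_i$ make each group a triple. So an instance with a
packing is solvable.

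In this section graphs carry positive integer vertex weights. A \emph{layout} is a
map $f$ from the vertices to $\mathbb Z$ with $|f(u)-f(v)|\le1$ for every edge
$uv$. We call the integers \emph{buckets}. The \emph{load} of $f$ is the largest
total weight in one bucket, and $\lambda(G)$ is the least load of a layout of $G$.
We will use two simple facts.
\begin{itemize}
\item[(F1)] The image $I(X)$ of a connected subgraph $X$ is an interval of at most
$|V(X)|$ buckets. If $X$ has weight $\omega$ and the load is less than $L$, then
$I(X)$ has more than $\omega/L$ buckets.
\item[(F2)] If $|x-y|\le P$, then a path with $P$ edges has a layout with its ends
in buckets $x$ and $y$ and at most two vertices in any bucket. To obtain it, walk
right from $x$ to $\lfloor(x+y+P)/2\rfloor$, wait for one step if $x+y+P$ is odd,
and walk left to $y$.
\end{itemize}

The reduction has two integer parameters, the number of levels $k\ge1$ and a weight
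$B\ge k(2N+6)$. Only one of its gadgets depends on the graph class. The task of
this gadget is to block a long stretch of the line on one side of a given vertex.
A long path of vertices of weight $B$ is the simplest example. The properties we
need are the following.

\begin{dfn}\label{dfn:stopper}
A \emph{stopper family} of density $\tau\ge1$ contains, for each integer $W\ge1$,
a weighted rooted tree called the \emph{stopper of reach $W$}. Let $H=3kW$. The
stopper has at most $\tau H$ vertices besides its root, and satisfies the following
when the weight of the root is ignored.
\begin{itemize}
\item[(S1)] Some layout of load at most $3B$ puts the root into bucket $0$ and all
other vertices into the buckets $1,\ldots,H$.
\item[(S2)] Every layout of load less than $kB$ puts weight at least $B$ into each
of the $W$ buckets directly to the left of the root, or into each of the $W$
buckets directly to its right.
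\end{itemize}
\end{dfn}

Fix a stopper family. We assemble our graphs from \emph{pieces}. A piece is a
weighted tree with a first and a last \emph{terminal} and a prescribed
\emph{width}, which is at most its number of vertices. To \emph{concatenate}
pieces we join the last terminal of each to the first terminal of the next by an
edge, and add up the widths. A \emph{wire} of width $x$ is a path on $x$ vertices
of weight $1$, and a \emph{bead} of width $x$ is a path on $x$ vertices of weight
$B$. Their terminals are their ends. Wires of width $0$ are omitted.

We define pieces $G_0,\ldots,G_k$, of which $G_0$ is a wire of width $1$. Suppose
that $G_{r-1}$ has $D$ vertices and width $w\le D$, and put
\[
K=16k\qquad\text{and}\qquad g=(N+1)D.
\]
The piece $G_r$ contains $N+1$ \emph{chains}, numbered $0,\ldots,N$. Chain $i$ is
built as follows.
\begin{itemize}
\item A \emph{link} is the concatenation of a wire of width $iD$, a copy of
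$G_{r-1}$, and a wire of width $g-iD-w$. It has width $g$.
\item A \emph{cell} of colour $c\in\{1,\ldots,5\}$ is a link followed by a bead of
width $g(K^c-1)$. It has width $gK^c$ and at most $2gK^c$ vertices. Its bead has
weight at least $BgK^c/2$.
\item A \emph{rod} of colour $c$ is a concatenation of cells of colour $c$. Rods of
colours $1,2,3$ are \emph{long} and have width $gK^7$. Rods of colours $4,5$ are
\emph{short} and have width $gK^6$.
\item The chain is the concatenation
$R_0\,J_0\,R_1\,J_1\cdots R_\ell\,J_\ell\,R_{\ell+1}$, where $R_j$ is a long rod of
colour $1+(j\bmod3)$. The pieces $J_j$ are called \emph{joints}.
\item For $i\ge1$ we take $\ell=b_i$. The joints $J_0$ and $J_\ell$ are short rods
of colour $4$, and all other joints are short rods of colour $5$.
\item Chain $0$ is the \emph{frame}, and for it we take $\ell=mb$. The joint $J_j$
is a short rod of colour $4$ if $b$ divides $j$. Otherwise it is a wire of width
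$gK^6$.
\end{itemize}
Let $F$ be the width of the frame. The \emph{body} is the concatenation of the
chains $0,\ldots,N$, each followed by a \emph{connecting wire} of width $F$. Let
$W$ be the number of vertices of the body, and let $H=3kW$. We obtain $G_r$ by
concatenating a wire of width $H$, the body, and another wire of width $H$, and
then attaching two stoppers of reach $W$. Their roots are identified with the first
terminal $u$ and the last terminal $v$ of the frame, which keep their weights. We
prescribe the width of $G_r$ to be $F+2H$. This is less than the sum of the widths
of its parts, because the chains are meant to lie on top of the frame.

Each chain has at most $2F$ vertices, so $W\le3(N+1)F$. Moreover
$F\le2(mb+2)gK^7$, and $G_r$ has at most $W+2H+2\tau H$ vertices. Each level thus
multiplies the number of vertices by at most $\tau(\sigma k)^{O(1)}$, and
\begin{equation}\label{eq:size}
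|V(G_k)|\le(\tau\sigma k)^{O(k)}.
\end{equation}

The next two lemmas show that the load of $G_k$ separates solvable from unsolvable
instances.

\begin{lem}\label{lem:yes}
If the \tp{} instance is solvable, then $\lambda(G_k)\le4B$.
\end{lem}
\begin{proof}
Call a layout of a piece of width $w$ \emph{straight} if it uses only $w$
consecutive buckets, with the first terminal in the leftmost and the last terminal
in the rightmost of them. We show by induction that $G_r$ has a straight layout of
load at most $3B+r(2N+6)$. This is clear for $r=0$, and for $r=k$ it gives the
lemma. Below, the wires, beads and stoppers of $G_r$ are those outside the copies
of $G_{r-1}$.

Lay out every copy of $G_{r-1}$ by induction, and give the wires and beads within
the chains one vertex per bucket. Placing these pieces side by side yields a
straight layout of each chain. Put the frame into the buckets $1,\ldots,F$. Take a
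packing whose numbers $x_i$ are multiples of three, and translate chain $i$ so that
its pieces $R_j$ and $J_j$ occupy the same buckets as the pieces $R_{x_i+j}$ and
$J_{x_i+j}$ of the frame.

Long rods that share buckets have the same colour, since three divides $x_i$. The
same holds for short rods. Indeed, colour $5$ occurs only at indices in the
interior of an interval of the packing, and colour $4$ only at multiples of $b$ and
at ends of intervals. Rods that share buckets therefore have their links in the
same buckets. Within these, the copies of $G_{r-1}$ of different chains are
disjoint, as they have offsets $iD$ and width at most $D$. Hence a bucket used by a
copy contains no bead vertex and no vertex of another copy. Also, chain $i$ uses
only the indices $x_i,\ldots,x_i+b_i+1$, and all $b_i$ are at least three. So each
bucket is used by at most two chains besides the frame.

Put the first outer wire and the stopper at $u$ into the buckets $1-H,\ldots,0$.
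Put the second outer wire and the stopper at $v$ into $F+1,\ldots,F+H$. For the
stoppers we use (S1), reflected in the case of $u$. Each connecting wire forms,
with its two neighbouring terminals, a path with $F+1$ edges whose ends lie in
$[1,F+1]$. We lay it out by (F2). It then stays within $[1,F+H]$, since $H\ge3F$.
The resulting layout is straight.

Apart from wires, a bucket holds part of one copy of $G_{r-1}$, or at most three
bead vertices, or part of one stopper, or nothing. This weight is at most
$3B+(r-1)(2N+6)$. The wires add at most $3$ from the chains, $2(N+1)$ from the
connecting wires, and $1$ from the outer wires, which is $2N+6$ in total.
\end{proof}

\begin{lem}\label{lem:no}
If the \tp{} instance is not solvable, then $\lambda(G_k)\ge kB$.
\end{lem}
\begin{proof}
We prove $\lambda(G_r)\ge rB$ by induction, the case $r=0$ being trivial. Let
$1\le r\le k$, and suppose that $f$ is a layout of $G_r$ of load less than $rB$. We
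will extract a packing from $f$, which is a contradiction. By induction, each copy
of $G_{r-1}$ puts weight at least $(r-1)B$ into some bucket. Therefore:
\begin{itemize}
\item[$(*)$] If $X$ is a copy of $G_{r-1}$, then the vertices outside $X$ do not
put weight $B$ or more into every bucket of $I(X)$.
\end{itemize}

Let $\mu=2gK^5$. A cell has at most $\mu$ vertices, and a joint has at most $K\mu$.
The \emph{core} of a rod $R$ is the interval obtained from $I(R)$ by deleting $\mu$
buckets at each end. A rod of width $x$ has weight at least $Bx/2$, so by (F1) its
image has more than $x/(2k)=8x/K$ buckets. Hence every core has more than $2\mu$
buckets, and the core of a long rod has more than $(4K-2)\mu$.

\medskip\noindent\emph{Step 1: rods of different colours have disjoint cores.}
Suppose that a bucket $x$ lies in the cores of rods $R$ and $R'$ of colours $c<c'$.
Some cell of $R'$ has a vertex in $x$. The image of this cell lies in
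$[x-\mu,x+\mu]$, which is contained in $I(R)$. By (F1) the image $J$ of its bead
has more than $gK^{c'}/(2k)\ge8gK^c$ buckets. Let $y$ be a middle bucket of $J$. As
$y\in I(R)$, some cell of $R$ has a vertex in $y$. This cell has at most $2gK^c$
vertices, so it is mapped into $J$, together with its copy of $G_{r-1}$. But the
bead puts weight at least $B$ into every bucket of $J$, which contradicts $(*)$.

\medskip
We write $R<R'$ if the core of $R$ lies entirely to the left of the core of $R'$.
By Step~1, any two rods of different colours are comparable. If two rods are joined
by an edge, then the union of their images is an interval, so at most $2\mu$
buckets lie between their cores. Similarly, at most $(K+2)\mu\le(4K-2)\mu$ buckets
lie between the cores of the rods $R_j$ and $R_{j+1}$ of a chain. Comparing with
the sizes of the cores, we obtain the following.
\begin{itemize}
\item[(a)] No rod lies, in the order $<$, between two rods joined by an edge.
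\item[(b)] No long rod lies between the rods $R_j$ and $R_{j+1}$ of a chain.
\end{itemize}

\noindent\emph{Step 2: no chain folds.}
Sort the long rods of all chains by the left ends of their cores, and call a
maximal run of rods of one colour a \emph{block}. Consecutive blocks have different
colours. So by Step~1 and transitivity, $R<R'$ whenever $R$ is in an earlier block
than $R'$. The rods $R_j$ and $R_{j+1}$ of a chain differ in colour, and so by (b)
they lie in adjacent blocks. The rods $R_j$ and $R_{j+2}$ also differ in colour, so
they do not lie in the same block. Hence each chain runs through consecutive blocks
in one direction. After reflecting $f$ if necessary, the frame runs from left to
right.

\medskip\noindent\emph{Step 3: the frame visits every block.}
All vertices of the body are less than $W$ buckets away from $f(u)$. By (S2) the
stopper at $u$ puts weight at least $B$ into each of the $W$ buckets on one side of
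$f(u)$. Suppose that this is the right side, and that the core of a rod $R$
contains a bucket $x\ge f(u)$. Then $x+\mu\in I(R)$, and a cell of $R$ with a
vertex in $x+\mu$ lies entirely to the right of $x$. It thus lies in those $W$
buckets, which contradicts $(*)$. The left side is symmetric. We conclude that all
cores lie strictly on one side of $f(u)$.

Consider the rods $R_0$ and $R_1$ of the frame. Since $u$ belongs to $R_0$, the
bucket $f(u)$ is at distance at most $\mu$ from the core of $R_0$. The core of
$R_1$ is to the right of that of $R_0$ and has more than $\mu$ buckets, so it has a
bucket to the right of $f(u)$. Hence all cores are to the right of $f(u)$. Fewer
than $\mu$ buckets lie between $f(u)$ and the core of $R_0$, so no rod $R$
satisfies $R<R_0$. Thus $R_0$ is in the first block. The same argument at $v$ shows
that $R_{mb+1}$ is in the last block.

\medskip
We can now number the blocks $0,\ldots,mb+1$, where block $t$ has colour
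$1+(t\bmod3)$. For $i\ge1$ let $x_i$ be the block of the rod $R_0$ of chain $i$. By
Step~2 and the order of the colours, the rod $R_j$ of this chain is in block
$x_i+j$. In particular $[x_i,x_i+b_i]\subseteq[0,mb]$. Say that a joint is
\emph{at $t$} if it connects rods in the blocks $t$ and $t+1$.

\medskip\noindent\emph{Step 4: short rods at the same $t$ have the same colour.}
Let the short rod $S$ connect $R$ to $R'$, and let the short rod $\tilde S$ connect
$\tilde R$ to $\tilde R'$. Here $R,\tilde R$ are in block $t$ and $R',\tilde R'$
are in block $t+1$. We have $R<S<R'$, since both $S<R<R'$ and $R<R'<S$ are excluded
by (a). In the same way $\tilde R<\tilde S<\tilde R'$. Suppose that $S$ and
$\tilde S$ differ in colour, and by symmetry that $S<\tilde S$. If $\tilde S<R'$,
then $\tilde S$ lies between $S$ and $R'$. If $R'<\tilde S$, then $R'$ lies between
$\tilde R$ and $\tilde S$. Both cases contradict (a).

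\medskip
Chain $i$ has a joint of colour $5$ at every integer in the interior of
$[x_i,x_i+b_i]$. There are joints of colour $4$ at the ends of all these intervals
and at all multiples of $b$ in $[0,mb]$. By Step~4, the interior of an interval
contains neither a multiple of $b$ nor an end of another interval. Two intervals
with a common interior point would therefore coincide. This is impossible, because
the $b_i$ are distinct. So the $x_i$ form a packing.
\end{proof}

\section{Consequences for Caterpillars, Grids and Trees}

To apply the reduction we have to supply stoppers and remove the weights. We use
two stopper families. The first keeps $G_k$ a caterpillar. The second has a shape
that does not depend on $B$, which will matter for \ldp.

\begin{lem}\label{lem:stoppers}
Each of the following defines a stopper family, where $H=3kW$.
\begin{itemize}
\item[(i)] Join the root to one end of each of $3B$ wires of width $H$. This family
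has density $3B$.
\item[(ii)] Join the root to one end of a bead of width $H$. This family has
density $1$.
\end{itemize}
\end{lem}
\begin{proof}
For (S1), put the $j$-th vertex of each wire or bead into bucket $j$. For (S2),
consider the window of the $2W+1\le3W$ buckets within distance $W$ of the root. If
the load is less than $kB$, the window holds weight less than $3WkB=HB$. In case
(i), fewer than $B$ wires lie entirely in the window. So at least $B$ wires leave
it on the same side, and each of them visits all $W$ buckets on that side. In case
(ii), the bead has weight $HB$ and must leave the window. It then visits all $W$
buckets on one side.
\end{proof}

For a weighted graph $G$, let $G^*$ be the unweighted graph obtained by attaching
$\omega-1$ new leaves to each vertex of weight $\omega$. We regard unweighted
graphs as having unit weights, so that $G^*=G$ for these.

\begin{lem}\label{lem:leaves}
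If $G$ has an edge, then $\lambda(G)/3\le\bw(G^*)\le2\lambda(G)$.
\end{lem}
\begin{proof}
Given a layout of $G$, put each new leaf into the bucket of its neighbour and
number the vertices bucket by bucket. Every edge lies within two consecutive
buckets, which gives the upper bound. Conversely, let $\pi$ be a numbering of $G^*$
of bandwidth $\beta$. Then $x\mapsto\lceil\pi(x)/\beta\rceil$ is a layout of $G^*$
with at most $\beta$ vertices per bucket. Restrict it to $G$. The weight in a bucket
$t$ equals the number of its vertices together with their new leaves, and all of
these lie in the buckets $t-1$, $t$ and $t+1$. So the load is at most $3\beta$.
\end{proof}

We can now prove the main result. It also holds for algorithms that only estimate
the optimum.

\begin{thm}\label{thm:cat}
For \bwp{} on caterpillars with $n$ vertices the following hold.
\begin{enumerate}
\item Unless $\mathrm P=\mathrm{NP}$, no polynomial time algorithm has a constant
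approximation ratio.
\item Unless $\mathrm{NP}\subseteq\mathrm{QP}$, no polynomial time algorithm has
ratio $(\log n)^{1-\varepsilon}$, for any constant $0<\varepsilon<1$.
\item Unless $\mathrm{NP}\subseteq\mathrm{SUBEXP}$, there is a constant $c>0$ such
that no polynomial time algorithm has ratio $c\log n/\log\log n$ for all large $n$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $B=k(2N+6)$ and use the stoppers of Lemma~\ref{lem:stoppers}(i). By induction
on $r$, the path between the terminals of $G_r$ contains all vertices of degree at
least three and all vertices of weight $B$. This is because concatenation joins
these paths end to end, and the stoppers are bundles of wires attached to the
resulting path. Hence $G_k^*$ is a caterpillar, and it has at most $B|V(G_k)|$
vertices. By Lemmas~\ref{lem:yes}, \ref{lem:no} and~\ref{lem:leaves}, its bandwidth
is at most $8B$ if the instance is solvable, and at least $kB/3$ otherwise.
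Together with~\eqref{eq:size} this gives the following property, for absolute
constants $c_0$ and $c_1$.
\begin{itemize}
\item[(G)] From an instance of size $\sigma$ and an integer $k$ we can compute, in
time $(\sigma k)^{O(k)}$, a number $\beta>0$ and a graph with
$k\le n\le(\sigma k)^{c_0k}$ vertices. Its optimum is at most $\beta$ if the
instance is solvable, and at least $k\beta/c_1$ otherwise.
\end{itemize}
The rest of the proof uses only (G). A polynomial time algorithm whose ratio on this
graph is less than $k/c_1$ decides the instance in time $(\sigma k)^{O(k)}$. We may
assume that $\sigma$ is large.

For the first statement, take $k$ to be a sufficiently large constant.

For the second, take $k=\lceil(\log\sigma)^{2/\varepsilon}\rceil$. The running time
is then quasi-polynomial in $\sigma$. We have
$\log n\le c_0k\log(\sigma k)=O(k^{1+\varepsilon/2})$, and therefore
$(\log n)^{1-\varepsilon}=o(k)$.

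For the third, suppose that $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$. As unary
\tp{} is NP-complete, there is a $\delta>0$ for which it cannot be decided in time
$O(2^{\sigma^\delta})$. Take $k=\lceil\sigma^{\delta/2}\rceil$, so that
$(\sigma k)^{O(k)}=O(2^{\sigma^\delta})$. Now $\log n\le c_2k\log k$ for a constant
$c_2\ge1$ that depends only on $\delta$. Since $x/\log x$ is increasing for large
$x$, we get $\log n/\log\log n\le c_2k$. So the ratio $c\log n/\log\log n$ is
impossible for any $c<1/(c_1c_2)$.
\end{proof}

The first statement was known~\cite{Unger98,DFU11}, and we include it because it
transfers to the next two theorems. The caterpillars above have vertices of high
degree. The next theorem shows that this is inessential.

\begin{thm}\label{thm:grids}
The three statements of Theorem~\ref{thm:cat} hold for caterpillars of maximum
degree three that are induced subgraphs of the square grid. In particular they hold
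for solid grid graphs.
\end{thm}
\begin{proof}
Let $T=G_k^*$ be the caterpillar of the previous proof, let $n$ be its number of
vertices, and let $Q=4n$. Root $T$ at the first vertex of its spine, and note that
the last vertex of the spine has no hairs. Replace every edge by a path with $Q$
edges. Then, for each spine vertex $x$ of $T$, detach the hairs at $x$ and reattach
them to the vertices at distances $0,2,4,\ldots$ after $x$ on the subdivided spine,
one to each. These distances are less than $Q/2$. The result $T^\circ$ is a
caterpillar of maximum degree three with $O(n^2)$ vertices. Draw its spine
horizontally and its hairs vertically. The hairs occupy distinct even columns, so
$T^\circ$ is an induced subgraph of the grid. Being a tree, it is solid.

We claim that $\lambda(T)/5\le\lambda(T^\circ)\le10\lambda(T)$. By
Lemma~\ref{lem:leaves} the bandwidths of $T$ and $T^\circ$ then agree up to a
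constant factor, so that (G) is preserved and the theorem follows. Let each vertex
$x$ of $T$ \emph{own} itself and, unless it is the root, the $Q-1$ new vertices on
the edge to its parent. Every vertex of $T^\circ$ has exactly one owner, and is at
distance less than $Q$ from it.

Let $f^\circ$ be an optimal layout of $T^\circ$. Adjacent vertices of $T$ are at
distance at most $2Q$ in $T^\circ$, so $f(x)=\lfloor f^\circ(x)/(2Q)\rfloor$ is a
layout of $T$. If a bucket of $f$ has $z$ vertices, then these own at least
$(z-1)Q$ vertices, which lie in $4Q$ consecutive buckets of $f^\circ$. Hence
$z\le4\lambda(T^\circ)+1\le5\lambda(T^\circ)$.

Conversely, let $f$ be an optimal layout of $T$, and set $f^\circ(x)=(Q/2)f(x)$ for
the vertices of $T$. Lay out the subdivided spine edges by (F2). Each reattachment
point is then within $Q/2$ buckets of the vertex at which its hair was originally
attached. So the ends of each remaining subdivided edge are at most $Q$ buckets
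apart, and (F2) applies to it too. A vertex $x$ of $T$ now owns at most two vertices
in any bucket $t$, and none unless $|(Q/2)f(x)-t|\le Q$. For fixed $t$ this allows
at most five values of $f(x)$, so the load is at most $10\lambda(T)$.
\end{proof}

For \ldp{} a small load is not enough, since vertices in the same bucket may be far
apart in the graph. We make the weight $B$ so large that these distances become
negligible.

\begin{thm}\label{thm:line}
The three statements of Theorem~\ref{thm:cat} hold for \ldp{} on unweighted trees.
\end{thm}
\begin{proof}
Use the stoppers of Lemma~\ref{lem:stoppers}(ii). The number $\nu$ of vertices of
$G_k$ then does not depend on $B$, and $\nu\le(\sigma k)^{O(k)}$
by~\eqref{eq:size}. Choose $B=\nu^2+k(2N+6)$. The tree $G_k^*$ has at most
$\nu B\le(\sigma k)^{O(k)}$ vertices.

In an embedding that shrinks no distance, any two vertices are at least $1$ apart.
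Numbering the vertices from left to right shows that the distortion is at least the
bandwidth. So if the instance is not solvable, the distortion is at least $kB/3$ by
Lemmas~\ref{lem:no} and~\ref{lem:leaves}.

If the instance is solvable, take a layout of $G_k$ of load at most $4B$. List the
vertices of $G_k$ bucket by bucket, each followed by its new leaves. Place the
vertices on the line in this order, with the gap between two consecutive vertices
equal to their distance in $G_k^*$. By the triangle inequality no distance shrinks.
A gap that ends in a new leaf has length at most $2$. There are fewer than $\nu$
other gaps, each of length at most $\nu$. An edge lies within two consecutive
buckets, and hence spans fewer than $8B$ gaps. Its length on the line is therefore
at most $16B+\nu^2\le17B$. This establishes (G) for \ldp, and the proof of
Theorem~\ref{thm:cat} applies.
\end{proof}

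\section{Conclusions}

We asked whether the best ratio for the bandwidth of caterpillars is close to
$\sqrt{\log n}$ or to $\log n$. Feige and Talwar~\cite{FT09} give a polynomial time
algorithm with ratio $O(\log n/\log\log n)$ on all caterpillars. By
Theorem~\ref{thm:cat}, its exponent of $\log n$ cannot be lowered unless
$\mathrm{NP}\subseteq\mathrm{QP}$. Unless $\mathrm{NP}\subseteq\mathrm{SUBEXP}$, the
ratio itself is optimal up to a constant factor. The lower bounds apply to trees,
planar graphs and general graphs as well, but for these classes they are not known
to be tight.

The reduction needs little from the graph class: paths, a way of simulating vertex
weights, and a stopper. The numbers of the \tp{} instance survive compression
because they are counted in changes of colour. Five colours are enough for every
instance, and so a level needs only a constant number of length scales. The same
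device may be useful for other objectives that charge for congestion along a line.

Two questions remain. Each level of our construction contains the whole instance,
so under $\mathrm P\ne\mathrm{NP}$ alone we exclude only constant ratios. Can a
ratio that grows with $n$ be excluded under this assumption? For \ldp{} on
unweighted graphs our lower bound is almost logarithmic, while the known ratios are
polynomial. Does this problem have a polylogarithmic approximation?

\end{document}
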